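\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\sr}{\mathsf r}
\newcommand{\no}{\noindent}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Ad}{Ad}
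\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The tt*-Toda equations of arbitrary Lie type]
{The connection problem for the tt*-Toda equations of arbitrary Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every complex simple Lie algebra we classify the solutions on $\C^\ast$
of the Toda equations of tt* type, and compute (i) their Stokes data,
(ii) their asymptotics at infinity, and (iii) their asymptotics at zero, up to
an error which is a positive power of $|z|$. The solutions are parametrized by
the closed Weyl alcove, as Guest and Ho expected. In the interior of the alcove
we prove the connection formula which Fateev predicted in types $A,D,E$, and
extend it to all types. On the boundary we obtain one closed formula, valid on
every face, for all the logarithmic terms.
\end{abstract}

\maketitle

\section{Introduction}

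\subsection{The equation and its linear system}

Let $\g$ be a complex simple Lie algebra of rank $l$, and $G$ the corresponding
simply connected group. Fix a Cartan subalgebra $\h$, with torus $T$ and roots
$\cR$, and let $\fa$ be the real span of the coroots. Let $\al_1,\dots,\al_l$
be simple roots and $-\al_0$ the highest root. Define positive integers
$n_i,k_i$ and the Coxeter number $h$ by
\[
\textstyle\sum_{i=0}^l n_i\al_i=0,\quad \sum_{i=0}^l k_i\al_i^\vee=0,\quad
n_0=k_0=1,\quad h=\sum_{i=0}^l n_i .
\]
The subject of this article is the system
\begin{equation}\label{toda}
2w_{z\bar z}=-\sum_{i=0}^l k_i\,e^{-2\al_i(w)}\al_i^\vee,\qquad w:\C^\ast\to\fa .
\end{equation}
For $\g=\mathfrak{sl}_{n+1}$ it reads
$2(w_i)_{z\bar z}=-e^{2(w_{i+1}-w_i)}+e^{2(w_i-w_{i-1})}$. The tt*-Toda
equations of Cecotti and Vafa \cite{CV}, and their Lie-theoretic version
\cite{GH}, are obtained by adding two conditions: $w$ is radial, and $w$ is
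fixed by a certain diagram symmetry (``anti-symmetry''). We assume neither.

Write $x=|z|=e^t$, and use a dot for $d/dt$. Let $X\mapsto -X^\ast$ be the
conjugation of a compact real form containing $\ii\fa$; all representations
carry Hermitian products invariant under this form. For $0\le i\le l$ choose
$e_i\in\g_{\al_i}$ such that $f_i=e_i^\ast$ satisfies $[e_i,f_i]=\al_i^\vee$.
Put
\[
E=\textstyle\sum_{i=0}^l\sqrt{k_i}\,e_i,\qquad W=\Ad(e^{-w})E .
\]
For radial $w$, equation \eqref{toda} says $\ddot w=-2x^2[W,W^\ast]$. This is
the compatibility condition of
\begin{equation}\label{lax}
\begin{cases}
\mu\partial_\mu\Psi=(x\mu W+\dot w-x\mu^{-1}W^\ast)\Psi\\
x\partial_x\Psi=(x\mu W+x\mu^{-1}W^\ast)\Psi ,
\end{cases}
\end{equation}
which is the system of \cite{GIL1} with $\mu$ replaced by $1/\mu$. The first
equation has irregular singularities at $\mu=0,\infty$. The connection problem
asks for the explicit relations between its monodromy data, the behaviour of
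$w$ at $x=0$, and the behaviour of $w$ at $x=\infty$.

\subsection{Background}

Guest, Its and Lin \cite{GIL1} found the global solutions and their Stokes
data when $\g=\mathfrak{sl}_{n+1}$ and there are two unknown functions.
Mochizuki \cite{Mo} treated all $n$ by the Kobayashi--Hitchin correspondence;
see also \cite{LM}. The connection problem for anti-symmetric solutions of type
$A_n$ is solved in \cite{GIL4}, extending \cite{MTW} and \cite{TW}, for
parameters in the interior of the parameter region. On the boundary,
logarithms of $\log x$ appear. There the constants have been computed in low
rank, notably for $n=1$ in \cite{MTW} and for $n=3$ in \cite{GIL3}, but
\cite{GIL4} gives only the leading term for general $n$.

For general $\g$, Guest and Ho \cite{GH} described the Stokes data by means of
Steinberg's cross-section, and computed it for certain solutions defined near
$x=0$. They expected, but did not prove, that the resulting polytope
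parametrizes the global solutions. Earlier, Fateev \cite[\S4]{Fa} had predicted
the asymptotics at both ends in types $A,D,E$, for interior parameters. His
derivation is a semiclassical limit of conjectural expectation values in
quantum Toda theory. We know of no proof of these formulae in types $D,E$.

We shall solve the connection problem for every $\g$ and every global
solution. The calculation in \cite{GIL4} rests on Barnes integrals for a scalar
o.d.e., a tool which is special to type $A$. We use no explicit solutions of
this kind. Instead we show that the unknown constant extends meromorphically in
the parameter and transforms in a simple way under the affine Weyl group.
Liouville's theorem then identifies it.

Several ingredients come from earlier work. Lemma \ref{apriori} is a version of
Ahlfors' lemma, which is a standard tool for harmonic bundles. Comparing the
limits $x\to\infty$ and $\mu\to\infty$ is in the spirit of \cite{Mo}, and
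comparing two limits of a recessive solution is an idea from the ODE/IM
correspondence \cite{LZ}. The gauge transformations of section \ref{secC} are
B\"acklund transformations of the kind studied in \cite{NY}, and our functional
equation is a classical counterpart of the reflection relations of \cite{Fa}.
Section \ref{secD} uses Kostant's solution of the open Toda lattice \cite{Ko2}.

Section \ref{results} states Theorems A--D. They are proved in sections
\ref{secA}--\ref{secD}, in that order.

\section{Results}\label{results}

For $m\in\h$ put
\[
a_i=a_i(m)=1+\al_i(m)\quad(0\le i\le l),\qquad \theta=(m+\rho)/h,
\]
where $\al_1(\rho)=\dots=\al_l(\rho)=1$. Let $\cA\subset\fa$ be the simplex on
which all $a_i\ge0$. The map $m\mapsto\theta$ identifies $\cA$ with the closed
fundamental alcove. Throughout, $C,\eps$ denote positive constants.

\medskip
\no{\bf Theorem A:} {\em For each $m\in\cA$ there is a unique solution $w_m$ of
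\eqref{toda} such that $w_m=-(m+o(1))\log|z|$ as $z\to0$. It is radial, it
decays exponentially at infinity, and it depends continuously on $m$. Every
smooth solution on $\C^\ast$ is one of the $w_m$.}

\begin{remark}
By uniqueness, an isometry of $\fa$ which permutes $\al_0,\dots,\al_l$ fixes
$w_m$ if and only if it fixes $m$. The anti-symmetry conditions of \cite{GIL1}
and \cite{GH} are of this form, so all our results apply to those equations.
The proof of Theorem A uses only that the $\al_i$ are $l+1$ spanning linear
forms with a positive linear relation. Hence it also covers the systems with
arbitrary exponents $a,b>0$ in Theorem A of \cite{GIL1}.
\end{remark}

We write elements of the subgroup generated by $e_i,f_i$ as $2\times2$
matrices, with $e_i=\sm0100$. Let $\sr_i=\sm0{-1}10$ in this subgroup, and put
\[
\Sigma(s)=\textstyle\prod_{i=1}^l\exp(s_ie_i)\,\sr_i,\qquad s\in\C^l .
\]
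As the Dynkin diagram is a tree, the conjugacy class of $\Sigma(s)$ does not
depend on the order of the factors. Steinberg \cite[Theorem 7.9]{St} proved
that the fundamental characters $\chi_1,\dots,\chi_l$ define a polynomial
automorphism $s\mapsto(\chi_j(\Sigma(s)))_j$ of $\C^l$. We may therefore define
entire functions $s_i(m)$, polynomial in the $\chi_j(e^{2\pi\ii\theta})$, by
\begin{equation}\label{sdef}
\chi_j(\Sigma(s(m)))=\chi_j(e^{2\pi\ii\theta}),\qquad 1\le j\le l.
\end{equation}
Let $\xi_i\in\h^\ast$ be the derivative of $s_i$ at $m=0$. The Stokes data of
\eqref{lax} reduces to $l$ ``Stokes numbers'', which we define in section
\ref{secB} following \cite{GH}.

\medskip
\no{\bf Theorem B:} {\em Let $m\in\cA$.

\no(i) The Stokes numbers of $w_m$ are $s_1(m),\dots,s_l(m)$, and they
determine $m$. The canonical solutions at $\mu=0$ and $\mu=\infty$ coincide.

\no(ii) The $\xi_i$ form a basis of $\h^\ast$, and there are $L_i>0$ such that
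$\sum_jk_j\xi_i(\al_j^\vee)\al_j=L_i^2\xi_i$. With $K_0$ the modified Bessel
function,
\[
\xi_i(w_m(x))=s_i(m)K_0(2L_ix)+O(e^{-(2L_i+\eps)x})\quad\text{as }x\to\infty .
\]}

\begin{remark}
In type $A$ we have $s_i(m)=\chi_i(e^{2\pi\ii\theta})$. For $\mathfrak{sl}_4$
and $m=-\frac12\mathrm{diag}(\gamma,\delta,-\delta,-\gamma)$ this gives
\[
s_1=-2\cos\tfrac\pi4(\gamma+1)-2\cos\tfrac\pi4(\delta+3),\quad
s_2=2+4\cos\tfrac\pi4(\gamma+1)\cos\tfrac\pi4(\delta+3),
\]
which are the expressions in Theorem B(i) of \cite{GIL1}. In types $A,D,E$,
Francone and Leclerc \cite[Proposition 8]{FL} show that Steinberg's coordinates
are the characters of the fundamental modules of the quantum affine algebra.
So the coefficients in (ii) are the characters predicted in \cite[(69)]{Fa}.
\end{remark}

Let $\bar k=\prod_ik_i^{n_i/2h}$, and define $b\in\fa$ by
$\al_i(b)=\log(\bar k^2/k_i)$ for $0\le i\le l$. These $l+1$ conditions are
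consistent because $\sum n_i\log(\bar k^2/k_i)=0$.

\medskip
\no{\bf Theorem C:} {\em If $m$ is in the interior of $\cA$, then
$w_m=-m\log x-c(m)+O(x^\eps)$ as $x\to0$, where
\[
2c(m)=2m\log\frac{\bar k}h+b-
\sum_{\al>0}\al^\vee\log\frac{\Gamma(\al(\theta))}{\Gamma(1-\al(\theta))}.
\]}

In types $A,D,E$ this is formula (65) of \cite{Fa}. As $w_0=0$, the right hand
side must vanish at $m=0$. This is a known identity for products of gamma
values (\cite[(66)]{Fa}, \cite{CS}), which we do not use in the proof.

Now let $m$ be any point of $\cA$, and put $J=\{j\mid a_j(m)=0\}$. The $\al_j$
with $j\in J$ form a base of the root system
$\cR_J=\{\al\mid\al(\theta)\in\Z\}$. Let $\cR_J^+$ be its positive roots,
$\mathcal W_J$ its Weyl group, and $G_J\supseteq T$ the corresponding connected
reductive subgroup of $G$. Let $e_J=\sum_{j\in J}e_j$, and let $\sr_J$ be the
product of the $\sr_j$ along a reduced word for the longest element of
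$\mathcal W_J$. Define $b_J$ in the span of the $\al_j^\vee$ ($j\in J$) by
$\al_j(b_J)=-\log k_j$. Let $\al^\sharp\in(0,1]$ be congruent to $\al(\theta)$
modulo $\Z$. For small $\nu\in\h$ put
\[
R(\nu)=2(m+\nu)\log\frac{\bar k}h+b-b_J-\sum_{\al\in\cR_J^+}\al^\vee\log h
-\sum_{\al\in\cR}\al^\vee\log\Gamma\Big(\al^\sharp+\frac{\al(\nu)}h\Big).
\]
The last sum is $\mathcal W_J$-equivariant, and the other constant terms add up
to a vector killed by all $\al_j$ ($j\in J$). Thus $R$ is the gradient of a
$\mathcal W_J$-invariant holomorphic function. That function is a holomorphic
function of the basic invariants, so by Chevalley's restriction theorem it
extends to an invariant function near the nilpotent cone of
$\mathrm{Lie}\,G_J$. We use the letter $R$ also for the gradient of the
extension. Only finitely many Taylor terms contribute to $R(e_J)$.

\medskip
\no{\bf Theorem D:} {\em Let $m\in\cA$. Let $\la$ be any weight which is
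dominant for $\cR_J^+$, and $v_\la$ a unit highest weight vector of the
corresponding irreducible $G_J$-module. Then, as $x\to0$,
\[
e^{2\la(w_m)}=x^{-2\la(m)}e^{-\la(b_J)}
\big\langle\exp\big(-2e_J\log x-R(e_J)\big)\,\sr_Jv_\la,\,v_\la\big\rangle\,
(1+O(x^\eps)).
\]}

The matrix coefficient is a polynomial in $\log x$. These $\la$ span $\h^\ast$,
so $w_m$ is determined up to $O(x^\eps)$. For $J=\emptyset$ we recover
Theorem C.

\begin{remark}
Take $\g=\mathfrak{sl}_{n+1}$, $h=n+1$ and $m=-\rho$. This is the solution
associated to the quantum cohomology of $\C P^n$. Here
\[
R(e_J)=-2e_J\log h-h\log\frac{\Gamma(1+e_J/h)}{\Gamma(1-e_J/h)} .
\]
If $\la$ is the first diagonal entry, then $x^{-n}e^{2\la(w_m)}$ is, up to a
factor $1+O(x^\eps)$, the coefficient of $\zeta^n$ in
\[
(x/h)^{-2\zeta}\,\Gamma(1+\zeta/h)^h\,\Gamma(1-\zeta/h)^{-h}.
\]
For $n=3$ this coefficient is
$-\frac43(\log\frac x4+\gamma_{\rm eu})^3-\frac1{24}\zeta(3)$, where
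$\gamma_{\rm eu}$ is Euler's constant and $\zeta(3)$ is the zeta value. This
agrees with \cite{GIL3}. See \cite{Gu} for the role of Gamma classes in this
context.
\end{remark}

\section{Classification of solutions: proof of Theorem A}\label{secA}

Identify $\fa$ with $\fa^\ast$ so that $|\al_0|^2=2$. Then
$k_i\al_i^\vee=n_i\al_i$, and \eqref{toda} becomes
\[
\Delta w=\nabla\cV(w),\qquad\cV(w)=\textstyle\sum_in_ie^{-2\al_i(w)} .
\]
The function $\cV$ has positive definite Hessian, its minimum is at $0$, and
$\cV(w)\ge\eps e^{\eps|w|}$. In particular
\begin{equation}\label{mono}
(\nabla\cV(w)-\nabla\cV(\tilde w),\,w-\tilde w)\ge0 .
\end{equation}

\subsection{An a priori bound}

\begin{lemma}\label{apriori}
Let $w$ be a solution on a disc of radius at most $1$, or on the punctured unit
disc. Let $\mathcal P|dz|^2$ be the complete metric of curvature $-1$ on this
domain. Then $\cV(w)\le C\mathcal P$, where $C$ depends only on $\g$.
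\end{lemma}

\begin{proof}
Put $\pi_i=n_ie^{-2\al_i(w)}/\cV$, so that $\sum\pi_i=1$. Convexity of
$\log\cV$ gives
\[
\Delta\log\cV(w)\ge-2\textstyle\sum\pi_i\al_i(\Delta w)
=4\cV\,\big|\sum\pi_i\al_i\big|^2 .
\]
We have $\prod(\pi_i/n_i)^{n_i}=\cV^{-h}$. So when $\cV\ge2h$ the point
$(\pi_i)$ lies in a compact subset of the simplex which avoids $(n_i/h)$, the
only zero of $\sum\pi_i\al_i$. Hence $\Delta\log\cV\ge2\cV/C$ wherever
$\cV\ge2h$.

Lift to the universal covering disc, and replace $\mathcal P$ by the complete
metric of a smaller concentric disc. This increases $\mathcal P$, so still
$\mathcal P\ge4$, and now $\cV/\mathcal P$ attains a maximum. At that point
either $\cV\le2h$, or $2\cV/C\le\Delta\log\mathcal P=2\mathcal P$. In both
cases $\cV/\mathcal P\le\max(h/2,C)$. Finally let the smaller disc exhaust the
larger one.
\end{proof}

\subsection{Properties of an arbitrary solution}

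Let $w$ be a solution on $\C^\ast$. By the lemma, $w$ is uniformly bounded for
$t\ge-1$, and
\begin{equation}\label{est1}
e^{2t-2\al_i(w)}\le C/t^2\qquad(t\le-1).
\end{equation}
In particular $w=O(1+|t|)$.

To see that $w$ is radial, let $y(z)=w(z)-w(e^{\ii\phi}z)$, and let $f(t)$ be
the $L^2$ norm of $y$ with respect to $\vartheta$, where $z=e^{t+\ii\vartheta}$.
As $y$ has mean zero on each circle, \eqref{mono} and Wirtinger's inequality
give $f\ddot f\ge\|y_\vartheta\|^2\ge f^2$ wherever $f>0$. So for $\delta>0$ the
function $f-\delta\cosh t$ has no positive maximum, and it tends to $-\infty$ at
both ends. Hence $f=0$.

For $x\ge1$, boundedness of $w$ gives $\Delta|w|^2\ge\eps^2|w|^2$. Comparing
$|w|^2$ with $Ce^{-\eps x}+\delta\log x$ and letting $\delta\to0$, we see that
$w$ decays exponentially in $x$. By the equation
$\ddot w=e^{2t}\nabla\cV(w)$, so do $\ddot w$ and $\dot w$.

By \eqref{est1} we have $|\ddot w|\le C/t^2$ for $t\le-1$. Hence there is
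$m\in\fa$ such that
\begin{equation}\label{est2}
|\dot w+m|\le C/|t|,\qquad|w+mt|\le C(1+\log|t|)\qquad(t\le-1),
\end{equation}
with $C$ independent of $w$. Then
$2t-2\al_i(w)=2a_it+O(1+\log|t|)$, so \eqref{est1} forces $m\in\cA$. If $m$ is
an interior point, then $\ddot w=O(e^{\eps t})$, and so
\begin{equation}\label{est3}
w=-mt-c(m)+O(e^{\eps t}),\qquad\dot w=-m+O(e^{\eps t})
\end{equation}
for some $c(m)\in\fa$.

\subsection{Uniqueness and existence}

If $w,\tilde w$ have the same $m$, then $|w-\tilde w|$ is convex in $t$ by
\eqref{mono}. It is $o(|t|)$ at $-\infty$ and tends to $0$ at $+\infty$, so it
vanishes.

Let $m$ be an interior point. Choose a smooth $w^0(t)$ equal to $-mt$ for
$t\le-1$ and to $0$ for $t\ge0$. Then $r=\ddot w^0-e^{2t}\nabla\cV(w^0)$ is
$O(e^{\eps t})$ as $t\to-\infty$. Let $w^N$ minimize
\[
\textstyle\int_{-N}^N\big(\frac12|\dot w|^2+e^{2t}\cV(w)\big)\,dt
\]
among functions which agree with $w^0$ at $\pm N$. This is a solution on an
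annulus. By Lemma \ref{apriori} the $w^N$ are locally uniformly bounded, so a
subsequence converges to a solution $w$ on $\C^\ast$. By \eqref{mono}, the
function
\[
|w^N-w^0|+\textstyle\int_{-\infty}^t(t-t')|r(t')|\,dt'
\]
is convex on $[-N,0]$. Its values at the two endpoints are bounded
independently of $N$. Hence $w=-mt+O(1)$, as required.

For any sequence $m_j\to m$ for which the $w_{m_j}$ exist, a subsequence of the
$w_{m_j}$ converges, and \eqref{est2} passes to the limit. This gives existence
on the boundary of $\cA$. Together with uniqueness, it gives continuity in $m$,
locally uniformly in $t$. \qed

\section{Stokes data: proof of Theorem B}\label{secB}

Let $w=w_m$. In the variables $p=x\mu$, $q=x/\mu$, the functions $\Phi=e^w\Psi$
and $\tilde\Phi=e^{-w}\Psi$ satisfy
\begin{align}
p\partial_p\Phi&=(pE+\dot w)\Phi,&
\partial_q\Phi&=\Ad(e^{2w})E^\ast\,\Phi,\label{pq}\\
q\partial_q\tilde\Phi&=(qE^\ast-\dot w)\tilde\Phi,&
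\partial_p\tilde\Phi&=\Ad(e^{-2w})E\,\tilde\Phi.\label{qp}
\end{align}
Letting $x\to0$ leads to two model equations, which make sense for any $m\in\h$:
\begin{equation}\label{model}
p\partial_p\Phi=(pE-m)\Phi,\qquad q\partial_q\tilde\Phi=(qE^\ast+m)\tilde\Phi .
\end{equation}

\no{\bf Step 1: Canonical solutions.}

We have $[E,E^\ast]=0$, and $E$ is regular semisimple by Kostant \cite{Ko1}.
Let $\h'$ be its centralizer, and $\cR'$ the roots of $\h'$. Put
\[
\omega=e^{2\pi\ii/h},\qquad\Pi=e^{2\pi\ii\rho/h},\qquad\tau=\Ad\Pi .
\]
Then $\tau E=\omega E$, so $\tau$ preserves the decomposition
$\g=\h'\oplus[E,\g]$. The fixed space of $\tau$ is $\h$, and $\h\cap\h'=0$.
Hence $\tau$ fixes no nonzero vector of $\h'$, and $\h\subseteq[E,\g]$.

We say that $\be\in\cR'$ belongs to the direction $\si\in\R$ if
$e^{\ii\si}\be(E)<0$. Such a direction is called singular. We use the following
standard result (\cite[\S2]{Bo}; see \cite{Si} for dependence on parameters).
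For $A\in\h$, $B\in\g$ and nonsingular $\si$, the equation
\begin{equation}\label{AB}
\partial_p\Phi=(E+A/p+B/p^2)\Phi
\end{equation}
has a unique $G$-valued solution $\Phi_\si$, on the universal cover of
$\C^\ast$, such that
\[
\Phi_\si e^{-pE}=1+O(1/p)\quad\text{as }p\to\infty,\quad|\arg p-\si|\le\pi/2 .
\]
It is holomorphic in $(A,B)$ and locally constant in $\si$. When $\si$
increases through a singular direction, $\Phi_\si$ is multiplied on the right
by a Stokes factor $\exp\sum S_\be$. Here $S_\be\in\g_\be$, and the sum is over
the roots belonging to that direction. The formal monodromy is trivial because
$A\in[E,\g]$.

For fixed $x$, the first equation of \eqref{lax} takes the form \eqref{AB} with
\begin{equation}\label{ABx}
A=\dot w,\qquad B=-x^2\Ad(e^{2w})E^\ast
=-\textstyle\sum\sqrt{k_i}\,e^{2t-2\al_i(w)}f_i .
\end{equation}
This defines the canonical solution $\Psi_\si=e^{-w}\Phi_\si$ at $\mu=\infty$.
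In the same way we define $\tilde\Psi_\si=e^w\tilde\Phi_\si$ at $\mu=0$, using
$E^\ast$ and the sector $|\arg q+\si|\le\pi/2$. The canonical solutions of
\eqref{model} will be written $\Phi_\si(p;m)$ and $\tilde\Phi_\si(q;m)$.

\medskip
\no{\bf Step 2: Recessive solutions.}

Fix a nonsingular $\si$, and let $\phi=\si\pm\pi/2$. Then
$\re(e^{\ii\phi}\be(E))\ne0$ for all $\be\in\cR'$. So in each irreducible
representation there is a unique eigenvalue $\ka$ of $E$ which minimizes
$\re(e^{\ii\phi}\ka)$. Let $v$ be a unit eigenvector; note that
$E^\ast v=\bar\ka v$. The two choices of $\phi$ give the highest and lowest
weight vectors for a positive system in $\cR'$. Therefore:

\smallskip
\no$(\ast)$ {\em An element of $G$ fixing all these $v$ is $1$. An element of
$\g$ killing them all is $0$.}
\smallskip

On the ray $\arg p=\phi$, call a vector solution $\varphi$ of
$\partial_p\varphi=(E+r(p))\varphi$ {\em recessive} if
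$e^{-\ka p}\varphi\to v$ as $p\to\infty$.

\begin{lemma}\label{rec}
(a) If $r$ is integrable at infinity, there is a unique recessive solution, and
$|e^{-\ka p}\varphi-v|\le\exp(\int_p^\infty\|r\|)-1$.

\no(b) Let $r=A(p)/p+B/p^2$, where $A(p)\in\h$ and
$1+|A|+|pA'|+|B|\le N$. Then there is a unique recessive solution, and
$|e^{-\ka p}\varphi-v|\le CN^2/|p|$ for $|p|\ge N^2$. If $A$ converges locally
uniformly within this class, so does $\varphi$.
\end{lemma}

\begin{proof}
(a) As $E$ is normal, $\|e^{(p-p')(E-\ka)}\|\le1$ when $|p|\le|p'|$ on the ray.
The function $y=e^{-\ka p}\varphi$ is recessive exactly when it is a bounded
solution of
\[
y(p)=v-\textstyle\int_p^\infty e^{(p-p')(E-\ka)}r(p')y(p')\,dp' .
\]
This Volterra equation gives the claim.

(b) Since $\h\subseteq[E,\g]$, there is a linear map $Y:\h\to\g$ with
$[Y(A),E]=A$. The substitution $\varphi=e^{Y(A)/p}\varphi_1$ removes the term
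$A/p$. It leaves a remainder $r_1$ with
\begin{equation}\label{rem}
\|r_1\|\le CN^2/|p|^2\qquad(|p|\ge N).
\end{equation}
Now apply (a). For the last statement, any subsequential limit of the
solutions satisfies the limiting equation and the same estimate, so it is
recessive.
\end{proof}

\no{\bf Step 3: Comparison of $\mu=0$ and $\mu=\infty$.}

\begin{proposition}\label{same}
We have $\Psi_\si=\tilde\Psi_\si$, and this function satisfies both equations
\eqref{lax}. Let $\psi=\Psi_\si v$, restricted to the quadrant
$\arg p=\phi=-\arg q$. Then
\[
\lim_{q\to0}e^w\psi=\Phi_\si(p;m)v,\qquad
\lim_{p\to0}e^{-w}\psi=\tilde\Phi_\si(q;m)v,
\]
where $p$ is fixed in the first limit and $q$ in the second.
\end{proposition}

\begin{proof}
For each $q$, let $e^{-\bar\ka q}\varphi(p,q)$ be the recessive solution of the
first equation of \eqref{pq}. Lemma \ref{rec}(b) applies uniformly in $q$,
because $\dot w$ and $\ddot w$ are bounded. Lemma \ref{rec}(a) also applies,
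with $\int_p^\infty\|r\|=2\int_t^\infty\|\dot w\|$. Thus
\begin{equation}\label{two}
e^{-\ka p-\bar\ka q}\varphi\to v\quad
\text{uniformly as }|p|\to\infty,\text{ and uniformly as }x\to\infty .
\end{equation}
Extend $\varphi(\cdot,q_0)$ to a solution $\hat\varphi$ of the compatible system
\eqref{pq}. As $p\to\infty$ we have $w\to0$, locally uniformly in $q$. So the
second equation of \eqref{pq} gives
\[
e^{-\ka p}\hat\varphi\to e^{(q-q_0)E^\ast}e^{\bar\ka q_0}v=e^{\bar\ka q}v .
\]
Hence $\hat\varphi=\varphi$, and $\psi=e^{-w}\varphi$ solves \eqref{lax} on the
quadrant.

By the first part of \eqref{two}, for fixed $x$ the function $\varphi$ is the
recessive solution of \eqref{AB}, \eqref{ABx}. Therefore $\psi=\Psi_\si v$.
By the second part of \eqref{two}, for fixed $p$ the function
$e^{-\ka p}e^{-w}\psi$ is the recessive solution of the first equation of
\eqref{qp}. So the same construction, with the roles of $p$ and $q$ exchanged,
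produces the same $\psi$. Therefore $\psi=\tilde\Psi_\si v$ as well, and
$\Psi_\si=\tilde\Psi_\si$ by $(\ast)$.

By compatibility, the element
$\Psi_\si^{-1}(x\partial_x-x\mu W-x\mu^{-1}W^\ast)\Psi_\si$ of $\g$ is
independent of $\mu$. It kills every $v$, so it is zero. Finally, the two limits
follow from Lemma \ref{rec}(b), since $\dot w\to-m$ as $x\to0$.
\end{proof}

In particular the $S_\be$ are independent of $x$. By \eqref{est1} and
\eqref{est2}, the coefficients \eqref{ABx} tend to $(-m,0)$ as $x\to0$. So {\em
the $S_\be$ are those of the first model equation.} This holds on the boundary
of $\cA$ too.

\medskip
\no{\bf Step 4: Computation of the Stokes numbers.}

The algebraic structure in this step is due to Guest and Ho \cite{GH}; we
derive it in our conventions. The roots belonging to directions in
$(\si,\si+\pi)$ form a positive system in $\cR'$. The map $\tau$ advances the
direction of each root by $2\pi/h$, and $|\cR'|=lh$. So exactly $l$ roots, one
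from each $\tau$-orbit, belong to directions in $(\si,\si+2\pi/h)$. They are
the positive roots $\be$ with $\tau^{-1}\be<0$.

Thus $\tau|_{\h'}$ has length $l$ in the Weyl group. As it has no fixed vector,
it is a product of all the simple reflections, and we number these in the order
in which they occur. Choose $g\in G$ carrying $\h$ and its simple roots to $\h'$
and its simple roots. The map $u\mapsto u\,\Pi u^{-1}\Pi^{-1}$ is surjective on
$\exp\h'$, so we can adjust $g$ to get $\Pi=g\,\sr_1\cdots\sr_l\,g^{-1}$. The
$l$ roots above, which we call $\be_1,\dots,\be_l$, then have root vectors
\[
\varepsilon_i=\Ad(g\,\sr_1\cdots\sr_{i-1})e_i .
\]
The $\be_i$ are triangular with respect to the simple roots, hence linearly
independent. If $\be_i+\be_j$ were a root it would be one of them, so the
$\varepsilon_i$ commute.

We define the {\em Stokes numbers} $s_i$ by $S_{\be_i}=s_i\varepsilon_i$. Then
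\[
\Phi_{\si+2\pi/h}=\Phi_\si Q,\qquad Q=\exp\textstyle\sum s_i\varepsilon_i,\qquad
Q\Pi=g\,\Sigma(s)\,g^{-1}.
\]
Uniqueness of canonical solutions gives the cyclic symmetry
\[
\Pi^{-1}\Phi_{\si+2\pi/h}(\omega p;m)\,\Pi=\Phi_\si(p;m).
\]
Hence $S_{\tau\be}=\tau S_\be$, so the $s_i$ determine all the Stokes factors.
Moreover
\begin{equation}\label{cyc}
\Pi^{-1}\Phi_\si(\omega p;m)\,Q\Pi=\Phi_\si(p;m).
\end{equation}

The function $\Xi=p^m\Phi_\si(p;m)$ satisfies
\begin{equation}\label{Xi}
p\partial_p\Xi=\big(\textstyle\sum_i\sqrt{k_i}\,p^{a_i}e_i\big)\Xi .
\end{equation}
So, when all $\re a_i>0$, we have holomorphic $G$-valued functions
\[
D(m)=\lim_{p\to0}p^m\Phi_\si(p;m),\qquad
\tilde D(m)=\lim_{q\to0}q^{-m}\tilde\Phi_\si(q;m),
\]
the second by the analogous argument. Multiplying \eqref{cyc} by $p^m$ and
letting $p\to0$, we obtain $Q\Pi=D^{-1}e^{2\pi\ii\theta}D$. By analytic
continuation, $\chi_j(Q\Pi)=\chi_j(e^{2\pi\ii\theta})$ for all $m\in\h$. This is
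\eqref{sdef}. The alcove parametrizes the conjugacy classes of the compact form
of $G$, so $s(m)$ determines $m\in\cA$. This proves (i).

\medskip
\no{\bf Step 5: Asymptotics at infinity.}

For $m=0$ we have $\Phi_\si=e^{pE}$, so $s(0)=0$. Let us differentiate
$\chi_j(Q\Pi)=\chi_j(e^{2\pi\ii m/h}\Pi)$ at $m=0$. The linear forms
$Z\mapsto\frac d{du}\big|_{u=0}\chi_j(e^{uZ}\Pi)$ on $\g$ are $\tau$-invariant.
They restrict to a basis of $\h^\ast$, because $\Pi$ is a regular element of
$T$. Averaging over $\tau$, we obtain
\[
\textstyle\sum_{k=0}^{h-1}\tau^k\sum_i\xi_i(y)\varepsilon_i=2\pi\ii\,y
\qquad(y\in\h).
\]
So the $\xi_i$ form a basis, and
\begin{equation}\label{comp}
\text{the $\g_{\be_i}$-component of $y\in\h$ is }\
\xi_i(y)\,\varepsilon_i/2\pi\ii .
\end{equation}
The operator $\ad E\,\ad E^\ast$ acts on $\h$ by
$y\mapsto\sum k_j\al_j(y)\al_j^\vee$, and on $\g_\be$ by $|\be(E)|^2$. This
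gives the eigenvalue equation in (ii), with $L_i=|\be_i(E)|$.

In a faithful representation put
\[
Z(\mu)=e^w\,\Psi_{\arg\mu}\,e^{-pE-qE^\ast}.
\]
This is holomorphic off the singular rays. By Proposition \ref{same},
$Z=1+O(1/\mu)$ at infinity and $Z=e^{2w}+O(\mu)$ at zero. Orient the rays
outwards. On each of them $Z_+=Z_-\mathcal J$, where
\[
\mathcal J=\exp\textstyle\sum_\be e^{-x|\be(E)|(|\mu|+1/|\mu|)}S_\be
\]
and $\be$ runs over the roots belonging to that ray. Cauchy's formula gives
\[
Z(\mu)=1+\frac1{2\pi\ii}\int\frac{Z_-(\mathcal J-1)}{\mu'-\mu}\,d\mu' .
\]
For $L>0$, the function $e^{-xL(r+1/r)}$ and its quotient by $r$ have $L^1$,
$L^2$ and $L^\infty$ norms $O(e^{-2Lx})$ on $r>0$. The Cauchy operator is
bounded on $L^2$ of the rays. So for large $x$ the function $Z_-$ is given by
the Neumann series. Substitute this series, put $\mu=0$, and take the
logarithm. Using $\int_0^\infty e^{-xL(r+1/r)}dr/r=2K_0(2Lx)$, we get
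\[
w=\frac1{2\pi\ii}\sum_{\be\in\cR'}K_0(2|\be(E)|x)\,S_\be
+\sum S_{\gamma_1}\cdots S_{\gamma_n}\,
O\big(e^{-2x\sum_j|\gamma_j(E)|}\big)+O(e^{-Nx}).
\]
Here $N$ is as large as we wish, the second sum is a finite sum over sequences
of roots with $n\ge2$, and its coefficients are scalars.

A term of the second sum contributes to the $\be_i$-component only if
$\sum\gamma_j=\be_i$. In that case $\sum|\gamma_j(E)|>L_i$. Indeed, equality
would force all the $\gamma_j$ to belong to the direction of $\be_i$, which
contradicts the linear independence of $\be_1,\dots,\be_l$. Now (ii) follows
from \eqref{comp}. \qed

\section{The constant at zero: proof of Theorem C}\label{secC}

We keep $\si$ fixed, and study $K(m)=\tilde D(m)D(m)^{-1}$.

\medskip
\no{\bf Step 1: Matching at the origin.}

\begin{proposition}\label{match}
If $m$ is in the interior of $\cA$, then $K(m)=e^{2c(m)}$.
\end{proposition}

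\begin{proof}
Let $\eta=\mu^m\psi$, with $\psi$ as in Proposition \ref{same}. By \eqref{lax},
\begin{align*}
p\partial_p\eta&=\big(p\Ad(\mu^m)W+\tfrac12(\dot w+m)\big)\eta,\\
q\partial_q\eta&=\big(q\Ad(\mu^m)W^\ast-\tfrac12(\dot w+m)\big)\eta .
\end{align*}
Let $|p|,|q|\le1$. By \eqref{est3}, the coefficient of $e_i$ in the first line
is $O(|p|^{a_i})$, the coefficient of $f_i$ in the second is $O(|q|^{a_i})$, and
$\dot w+m=O(|pq|^{\eps})$. Hence $\eta$ is bounded, and extends continuously to
the closed square $0\le|p|,|q|\le1$.

We have $\mu=p/x=x/q$ and $x^me^w\to e^{-c}$. So Proposition \ref{same} gives
\[
\eta(p,0)=e^cp^m\Phi_\si(p;m)v,\qquad
\eta(0,q)=e^{-c}q^{-m}\tilde\Phi_\si(q;m)v .
\]
At the corner we obtain $e^cDv=e^{-c}\tilde Dv$. Now apply $(\ast)$.
\end{proof}

\no{\bf Step 2: Continuation and growth.}

We work in a faithful representation $V$. Let $\cH$ be the locally finite family
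of hyperplanes $n+\la(m)-\la'(m)=0$, where $n\in\Z\setminus\{0\}$ and
$\la\ne\la'$ are weights of $V$. It contains all the {\em walls}
$\al(\theta)=k$, where $\al\in\cR$ and $k\in\Z$.

\begin{lemma}\label{growth}
The functions $D,\tilde D$ extend meromorphically to $\h$, and are holomorphic
and $G$-valued off $\cH$. At distance at least $\delta$ from $\cH$, they and
their inverses are bounded by $\exp(C_\delta N^2)$, where $N=1+|m|$.
\end{lemma}

\begin{proof}
It suffices to treat $D$, and we need not consider inverses as $\det D=1$.
The Frobenius solution of \eqref{model} is $P(p)p^{-m}$, where
\[
P=\textstyle\sum_{n\ge0}P_np^n,\qquad P_0=1,\qquad(n+\ad m)P_n=EP_{n-1}.
\]
Each $P_n$ is a combination of words $e_{i_1}\cdots e_{i_n}$. When all
$\re a_i>0$, the series $p^mPp^{-m}$ is the iterated integral solution of
\eqref{Xi} with value $1$ at $p=0$. Hence $D=P(1)^{-1}\Phi_\si(1;m)$, and this
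formula gives the continuation. At distance at least $\delta$ from $\cH$ we have
\[
\|P_n\|\le C\|P_{n-1}\|/\max(\delta,n-CN),
\]
so $\|P(1)\|\le\exp(C_\delta N)$.

Next put $Z=e^{Y(m)/p}\Phi_\si(p;m)e^{-pE}$, with $Y$ as in Lemma \ref{rec}.
Then $\partial_pZ=[E,Z]+r_1Z$, where $r_1$ satisfies \eqref{rem}. On the line
$\re(e^{-\ii\si}p)=d$, with $d\ge N$, we have $Z\to1$ at both ends. Decompose
$Z-1$ into eigencomponents of $\ad E$. Integrate each component from an end of
the line for which its exponential kernel has modulus at most $1$. This gives
\[
\sup\|Z-1\|\le CN^2d^{-1}\sup\|Z\| .
\]
So $\|Z\|\le2$ on the line if $d=2CN^2$. Gronwall's inequality, along a path
from $de^{\ii\si}$ to $1$, now bounds $\Phi_\si(1;m)$ by $\exp(CN^2)$.
\end{proof}

By Proposition \ref{match} and the identity theorem, $K$ takes values in $T$
everywhere off $\cH$. For a weight $\la$ we write $K^\la$ for the corresponding
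meromorphic function. For $u\in\C^\ast$ we write $u^{\al^\vee}$ for the element
$\exp(\al^\vee\log u)$ of $T$.

\medskip
\no{\bf Step 3: The affine Weyl group.}

The maps $r_i(m)=m-a_i\al_i^\vee$ ($0\le i\le l$) are the reflections in the
faces of $\cA$, and they generate the affine Weyl group. Let $\bar r_i$ be the
linear part of $r_i$. Call $m_\ast$ a general point of the $i$-th face if
$a_i(m_\ast)=0$ and $a_j(m_\ast)>0$ for $j\ne i$.

\begin{proposition}\label{refl}
For $0\le i\le l$ we have
\begin{equation}\label{fe}
K(r_im)=(-a_i^2/k_i)^{\al_i^\vee}\ \bar r_iK(m).
\end{equation}
If $\la(\al_i^\vee)=0$, then $K^\la$ is holomorphic and nonzero near a general
point of the $i$-th face.
\end{proposition}

\begin{proof}
Let $m$ be near a general point $m_\ast$ of the face, and put
$y=\sqrt{k_i}/a_i$. The function $U=\exp(y(p^{a_i}-1)e_i)$ is holomorphic in $m$,
even where $a_i=0$. By \eqref{Xi},
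\[
p\partial_p(U^{-1}\Xi)=
\Ad(U^{-1})\big(\textstyle\sum_{j\ne i}\sqrt{k_j}\,p^{a_j}e_j\big)\,U^{-1}\Xi .
\]
The coefficient is $O(|p|^\eps)$, uniformly for $m$ near $m_\ast$. So
$U^{-1}\Xi$ tends, as $p\to0$, to a $G$-valued function $D_i(m)$ which is
holomorphic near $m_\ast$. For $\re a_i>0$ we find that $D=\exp(-ye_i)D_i$, and
this persists by analytic continuation. Hence, for $a_i\ne0$,
\begin{equation}\label{Dwall}
D(m)=\lim_{p\to0}\exp(-yp^{a_i}e_i)\,p^m\,\Phi_\si(p;m).
\end{equation}

Let $g_i=\exp(-f_i/(yp))$. We have $[f_i,e_j]=0$ for $j\ne i$, and so
\begin{align*}
\Ad(g_i)(pE-m)+(p\partial_pg_i)g_i^{-1}
&=pE-m+a_i\al_i^\vee+\frac{-a_i+\al_i(m)+1}{yp}\,f_i\\
&=pE-r_im .
\end{align*}
Since $g_i=1+O(1/p)$, it follows that $\Phi_\si(p;r_im)=g_i\Phi_\si(p;m)$.
Replacing $m$ by $r_im$ changes the signs of $a_i$ and $y$. A calculation with
$2\times2$ matrices gives
\[
\exp(yp^{-a_i}e_i)\ p^{r_im}g_i\,p^{-m}\ \exp(yp^{a_i}e_i)=\sm0y{-1/y}0 .
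\]
Hence \eqref{Dwall} yields $D(r_im)=\sm0y{-1/y}0D(m)$.

The same argument applies to the second model equation, with $e_i,f_i$
exchanged and $m,\al_i,\al_i^\vee$ replaced by their negatives. It gives
\[
\tilde D=\exp(-yf_i)\tilde D_i,\qquad
\tilde D(r_im)=\sm0{-1/y}y0\tilde D(m),
\]
with $\tilde D_i$ holomorphic near $m_\ast$. As
$\sm0{-1/y}y0\sm0y{-1/y}0^{-1}=(-y^{-2})^{\al_i^\vee}$, we obtain \eqref{fe}
near $m_\ast$, and hence everywhere.

Finally, if $\la(\al_i^\vee)=0$, an extremal vector of weight $\la$ is killed by
$e_i$ and $f_i$. The holomorphic $G$-valued function
$\tilde D_iD_i^{-1}=\exp(yf_i)K\exp(-ye_i)$ multiplies this vector by $K^\la$.
This proves the last statement.
\end{proof}

\no{\bf Step 4: Identification of $K$.}

Put $\hat\al=\al(\theta)$ for $\al>0$ and $\hat\al=1+\al(\theta)$ for $\al<0$.
This is the smallest positive affine root with linear part $\al$, and
$\hat\al_i=a_i/h$ for $0\le i\le l$. Theorem C asserts that $K$ is equal to
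\[
K_\Gamma(m)=e^{2m\log(\bar k/h)+b}\prod_{\al\in\cR}\Gamma(\hat\al)^{-\al^\vee}.
\]

We first check that $K_\Gamma$ satisfies \eqref{fe}. The reflection $r_i$
permutes the positive affine roots other than $\hat\al_i$. Hence it permutes the
$\hat\al$ with $\al\ne\pm\al_i$. The other two are $u=a_i/h$ and $1-u$, and they
become $-u$ and $1+u$. So the product contributes to
$K_\Gamma(r_im)/\bar r_iK_\Gamma(m)$ the factor
\[
\Big(\frac{\Gamma(1+u)\Gamma(1-u)}{\Gamma(-u)\Gamma(u)}\Big)^{\al_i^\vee}
=(-a_i^2/h^2)^{\al_i^\vee}.
\]
The exponential contributes
$\exp\big((\al_i(b)-2\log(\bar k/h))\al_i^\vee\big)=(h^2/k_i)^{\al_i^\vee}$.
This proves \eqref{fe} for $K_\Gamma$.

Thus $F=K/K_\Gamma$ satisfies
\begin{equation}\label{equiv}
F(r_im)=\bar r_iF(m),\qquad0\le i\le l .
\end{equation}
We claim that no $F^\la$ has a zero or a pole. Its divisor is supported on
$\cH$. It is holomorphic and nonzero near the interior of $\cA$ and so, by
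\eqref{equiv}, near every open alcove. A hyperplane of $\cH$ which is not a wall
meets some open alcove, so it does not occur in the divisor. By \eqref{equiv}
again, it remains to consider the walls $a_i=0$.

The order of $F^\la$ along this wall is additive in $\la$. It vanishes when
$\la(\al_i^\vee)=0$, by Proposition \ref{refl} and the formula for $K_\Gamma$.
It also vanishes when $\la=\al_i$, because $F^{\al_i}\circ r_i=1/F^{\al_i}$ and
$r_i$ preserves orders along the wall. Hence it vanishes for all $\la$, which
proves the claim.

We may therefore write $F=e^f$, with $f:\h\to\h$ entire. By Proposition
\ref{match} we can choose $f$ to be $\fa$-valued on the interior of $\cA$, and
hence on all of $\fa$.

By Lemma \ref{growth} and Stirling's formula, $F^{\pm1}$ are bounded by
$\exp(C_\delta N^2)$ at distance at least $\delta$ from $\cH$. Fix $\nu\in\h$
parallel to no hyperplane of $\cH$. The number of these hyperplanes which meet
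a ball of given radius is bounded. So there is $\delta>0$ such that every $m$ is
the centre of a circle $\{m+\zeta\nu\mid|\zeta|=r\}$, with $1\le r\le2$, which
stays at distance at least $\delta$ from $\cH$. By the maximum principle the
bound holds everywhere. Thus $|\re f|\le CN^2$, and $f$ is a polynomial.

As $\exp$ is injective on $\fa$, \eqref{equiv} gives $f(r_im)=\bar r_if(m)$. The
affine Weyl group contains a lattice of translations of rank $l$, so the
polynomial $f$ is constant. This constant is fixed by every $\bar r_i$, so it is
zero. Hence $K=K_\Gamma$, and Theorem C follows from Proposition \ref{match}.
\qed

\section{The boundary: proof of Theorem D}\label{secD}

Fix $m\in\cA$. Let $\nu$ be small, with $m+\nu$ in the interior of $\cA$. Then
$\al_j(\nu)>0$ for $j\in J$. Put $u_\nu=-w_{m+\nu}-mt-\frac12b_J$.

At the point $m$ we have $\hat\al=0$ for $\al\in\cR_J^+$, and
$\hat\al=\al^\sharp$ for all other roots. Using $\Gamma(u)=\Gamma(1+u)/u$, we can
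therefore write Theorem C as
\begin{equation}\label{scat}
2u_\nu=2\nu t+R(\nu)+\textstyle\sum_{\al\in\cR_J^+}\al^\vee\log\al(\nu)+o(1),
\qquad t\to-\infty .
\end{equation}
We shall compare $u_\nu$, uniformly in $\nu$, with a solution of the open Toda
lattice
\begin{equation}\label{open}
\ddot U=2\textstyle\sum_{j\in J}e^{2\al_j(U)}\al_j^\vee .
\end{equation}

\no{\bf Step 1: The comparison solution.}

Let $N_\pm$ be the maximal unipotent subgroups of $G_J$ given by $\pm\cR_J^+$.
Let $w_J$ be the longest element of $\mathcal W_J$, and put
$f_J=\sum_{j\in J}f_j$. Define
\[
X=e_J+\nu,\qquad g(t,\nu)=\exp(-2tX-R(X))\,\sr_J .
\]
This is holomorphic in $\nu$ near $0$.

\begin{lemma}\label{kostant}
For $t\ll0$ we have $g=g_-e^{-2U}g_+$ with $g_\pm\in N_\pm$, where $U$ satisfies
\eqref{open} and has the asymptotics \eqref{scat}.
\end{lemma}

\begin{proof}
There is a unique $n_\nu\in N_+$ such that $X=\Ad(n_\nu)\nu$. Then
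\[
g=n_\nu\,e^{-2t\nu-R(\nu)}\,n_\nu^{-1}\sr_J .
\]
The highest weight dominates as $t\to-\infty$, so
\[
\langle gv_\la,v_\la\rangle=e^{-\la(2t\nu+R(\nu))}
\big(\langle n_\nu^{-1}\sr_Jv_\la,v_\la\rangle+o(1)\big).
\]
To get the factorization and the asymptotics, it therefore suffices to show that
\begin{equation}\label{gauss}
n_\nu^{-1}\sr_J\in N_-\,H\,N_+,\qquad
H=\textstyle\prod_{\al\in\cR_J^+}\al(\nu)^{-\al^\vee}.
\end{equation}
For this we allow $\nu$ to be any $\cR_J$-regular element. With $a=\al_j(\nu)$
we have
\[
\Ad(e^{af_j})(e_J+\nu)=e_J+\bar r_j\nu .
\]
So $n_{\bar r_j\nu}^{-1}e^{af_j}n_\nu$ conjugates $\nu$ to $\bar r_j\nu$, and
hence lies in $T\sr_j$. Projecting to the Levi factor of the minimal parabolic
subgroup for $j$, we see that it is equal to
\[
e^{-e_j/a}\,e^{af_j}\,e^{-e_j/a}=\sr_j\,a^{\al_j^\vee}.
\]
Thus $n_\nu^{-1}=a^{-\al_j^\vee}\sr_j^{-1}n_{\bar r_j\nu}^{-1}e^{af_j}$. Iterate
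this along a reduced word for $w_J$. Each root of $\cR_J^+$ occurs once, and we
obtain $n_\nu^{-1}\in H\,\sr_J^{-1}N_+N_-$. This gives \eqref{gauss}.

It remains to verify \eqref{open}. We have $\dot g=-2Xg$ and
\[
\Ad(g^{-1})X=\Ad(\sr_J^{-1})X=w_J\nu-f_J .
\]
Put $\Lambda=\Ad(g_-^{-1})X=\Ad(e^{-2U}g_+)(w_J\nu-f_J)$. The first expression
shows that the strictly upper triangular part of $\Lambda$ is $e_J$. The second
shows that its strictly lower triangular part is $-\Ad(e^{-2U})f_J$. Comparing
triangular parts in $\Ad(g_-^{-1})(\dot gg^{-1})=-2\Lambda$, we find that
\[
\Lambda=e_J+\dot U-\Ad(e^{-2U})f_J,\qquad
g_-^{-1}\dot g_-=2\Ad(e^{-2U})f_J .
\]
The $\h$-component of $\dot\Lambda=[\Lambda,g_-^{-1}\dot g_-]$ is now
\eqref{open}.
\end{proof}

\no{\bf Step 2: A uniform estimate.}

By \eqref{toda},
\[
\ddot u_\nu=2\textstyle\sum_{j\in J}e^{2\al_j(u_\nu)}\al_j^\vee+r,
\]
where $r$ collects the terms with $i\notin J$. Put
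$\eps=\min_{i\notin J}a_i(m)$. By \eqref{est1} and \eqref{est2},
\[
e^{2\al_j(u_\nu)}\le C/t^2\quad(j\in J),\qquad|r|\le Ce^{\eps t}
\]
for $t\le-1$, with $C$ independent of small $\nu$. Consider the equation
\[
y(t)=\int_{-\infty}^t(t-t')\Big(2\sum_{j\in J}e^{2\al_j(u_\nu)}
(e^{2\al_j(y)}-1)\al_j^\vee-r\Big)(t')\,dt'
\]
in the norm $\sup_{t\le t_0}e^{-\eps t}|y(t)|$. The integral operator has norm
$\eps^{-2}$. For $|y|\le1$ the integrand has Lipschitz constant at most
$C/t_0^2$. So, for some $t_0\ll0$ independent of $\nu$, the contraction
principle gives a solution with $|y|\le Ce^{\eps t}$ on $t\le t_0$, where $C$ is
independent of $\nu$.

The function $u_\nu+y$ satisfies \eqref{open} and \eqref{scat}. Its difference
$d$ from $U$ tends to $0$ at $-\infty$. Since $\al_j(\nu)>0$, it satisfies
$|\ddot d|\le C_\nu e^{\delta t}|d|$ for some $\delta=\delta(\nu)>0$.
Integrating twice, we see that $d=0$ for $t\ll0$. Thus
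\[
e^{-2\la(u_\nu+y)}=\langle g(t,\nu)v_\la,v_\la\rangle
\]
for $t\ll0$. Both sides are real analytic in $t$, so the identity holds for all
$t\le t_0$.

\medskip
\no{\bf Step 3: Passing to the limit.}

We have shown that
\[
\big|2\la(u_\nu(t))+\log\langle g(t,\nu)v_\la,v_\la\rangle\big|\le Ce^{\eps t}
\qquad(t\le t_0),
\]
with $C$ and $t_0$ independent of $\nu$. Fix $t$ and let $\nu\to0$. By
Theorem A we have $u_\nu(t)\to-w_m(t)-mt-\frac12b_J$, and by construction
$g(t,\nu)\to\exp(-2te_J-R(e_J))\,\sr_J$. The resulting inequality is
Theorem D. \qed

\end{document}
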